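\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{xspace}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{paralist}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{observation}{Observation}
\newtheorem{condition}{Condition}
\theoremstyle{definition}
\newtheorem{algrule}{Rule}

\newcommand{\fera}{\textsc{FERA}\xspace}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dep}{dep}
\DeclareMathOperator{\reg}{reg}

\title{Cubic Augmentation and Maximum Matching\\ of Planar Graphs in Near-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the problem of adding edges to an embedded planar graph, without crossings, so that it becomes 3-regular. Hartmann, Rollin and Rutter solved it in $O(n^{1.5})$ time, and with a recent matching algorithm for general graphs their method runs in randomized $n^{1+o(1)}$ time. We give a deterministic algorithm with running time $O(n\log^8 n)$. The same bound holds if the result has to be biconnected. If it has to be connected, the bound is multiplied by the largest number of components on one face. We obtain these results by showing that a maximum matching of any planar graph, bipartite or not, can be computed deterministically in $O(n\log^8 n)$ time. Conversely, planar perfect matching reduces to the augmentation problem in linear time.
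\end{abstract}

\section{Introduction}

To \emph{augment} a simple graph is to add edges between non-adjacent vertices. One usually asks for an augmentation with prescribed connectivity or degrees, and for planar input one wants the result to be planar as well. We study the following problem.

\medskip\noindent\textbf{Problem:} \textsc{Fixed-Embedding Planar 3-Regular Augmentation} (\fera)\\
Instance: A simple graph $G$ on $n$ vertices with a planar embedding\\
Task: Draw new edges into the faces, without crossings, so that a simple 3-regular graph results.
\smallskip

\noindent In \emph{$c$-connected} \fera the result must also be $c$-connected; $c=0$ is the basic problem.

Hartmann, Rollin and Rutter~\cite{hrr12} solve the cases $c=0,1,2$ in $O(n^{2.5})$ time. They prove NP-hardness for $c=3$, and for the variant in which the embedding may be changed. Their algorithms compute a subgraph with prescribed degrees in a non-planar auxiliary graph. With auxiliary graphs of linear size they reach $O(n^{1.5})$ time~\cite{hrr15}. A recent preprint of OpenAI~\cite{openai} finds such subgraphs, and maximum matchings, in randomized almost-linear time. Together these results give a Monte Carlo algorithm for \fera with running time $n^{1+o(1)}$.

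For maximum matching in planar graphs, the algorithm of Micali and Vazirani~\cite{mv} takes $O(n^{1.5})$ time. Mucha and Sankowski~\cite{ms} give a randomized $O(n^{\omega/2})$ algorithm, where $\omega$ is the exponent of matrix multiplication, and \cite{openai} gives randomized $n^{1+o(1)}$ time. Borradaile et al.~\cite{bkmnw} achieve $O(n\log^3n)$ for bipartite planar graphs. We know of no earlier bound of the form $n\log^{O(1)}n$, even with randomization, for \fera or for matching in all planar graphs.

\paragraph{Contribution and Outline.}
Our result on augmentation is the following.

\begin{theorem}\label{thm:fera}
\fera and biconnected \fera can be solved deterministically in $O(n\log^8n)$ time. Connected \fera can be solved deterministically in $O(zn\log^8n)$ time, where $z$ is the largest number of connected components incident to one face.
\end{theorem}

In Section~\ref{sec:reduction} we turn the characterization from~\cite{hrr12} into a \emph{planar} matching problem. We also give a linear-time reduction in the other direction, so every algorithm for \fera is an algorithm for planar perfect matching. Most of the paper is therefore devoted to the next theorem.

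\begin{theorem}\label{thm:matching}
A maximum matching of a planar graph on $n$ vertices can be computed deterministically in $O(n\log^8n)$ time.
\end{theorem}

Edmonds' search~\cite{edmonds} is slow because one augmentation may discard much of what has been explored. We let every exposed vertex send out a token. The tokens advance at the same pace along edge-disjoint routes, and we explore only where a token stands. Everything that is discarded during $a$ augmentations lies behind a cut of size $2a$, so at most $2a$ tokens work in vain at any time. Planarity serves to move tokens quickly through the explored part. Section~\ref{sec:disks} provides the data structure for this, and Section~\ref{sec:matching} contains the algorithm. The proof of one lemma is postponed to Section~\ref{sec:summary}.

Several ingredients are borrowed. Our search graph is a variant of Edmonds' alternating forest. The algorithm in~\cite{openai} keeps a state of the same kind and also shrinks minimal tight sets, but controls the search by continuous optimization. The data structure rests on the duality between planar flows and distances~\cite{mn} and on the compact encoding of unit-Monge matrices~\cite{tiskin,agmw}; see also~\cite{postnikov}. The search for blossoms adapts the local cut search of Chechik et al.~\cite{chilp}, and the scheduling of tokens resembles conservative distributed simulation~\cite{cm}.

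\section{Preliminaries}

A \emph{plane} graph is a graph embedded in the sphere, and a graph is \emph{subcubic} if all degrees are at most~3. We may assume that instances of \fera are subcubic. By $\nu(G)$ we denote the size of a maximum matching. A vertex not covered by a matching is \emph{exposed}. A graph is \emph{factor-critical} if deleting any one vertex leaves a graph with a perfect matching.

We use two standard operations~\cite{biedl,ms}. One subdivides an edge twice. The other replaces a vertex of degree $d$ by a path on $2d-1$ vertices, with the old edges attached at the odd positions. Both preserve planarity and the number of vertices exposed by a maximum matching, and maximum matchings can be translated back in linear time. Hence matching instances may be assumed subcubic, too.

For a digraph $D$, let $\rho_D(X)$ be the number of arcs entering the vertex set $X$. This function is submodular. The following facts are elementary.

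\begin{observation}\label{obs:reverse}
Reversing a directed path from $x$ to $y$ changes $\rho_D(X)$ by $|X\cap\{x\}|-|X\cap\{y\}|$. Reversing a directed cycle changes neither $\rho_D$ nor reachability. Two orientations with the same in-degrees differ by the reversal of arc-disjoint cycles.
\end{observation}

\section{3-Regular Augmentation and Planar Matching}\label{sec:reduction}

\subsection{Feasible Assignments for a Face}

A vertex of degree $i<3$ has $3-i$ \emph{valencies}. We call it \emph{forced} if it is incident to only one face, and \emph{optional} otherwise. An optional vertex has degree~2 and lies on a cycle, whereas all edges at a forced vertex are bridges. So no forced vertex is adjacent to an optional one. An \emph{assignment} gives each of these vertices, with its valencies, to an incident face. For a face $f$, let $A_f$ be the set of optional vertices assigned to it, $p_f$ the number of valencies of its forced vertices, and $z_f$ the number of incident components.

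The parity condition of~\cite{hrr12} asks that $p_f+|A_f|$ is even. Their matching condition lists small vertex sets that demand valencies from outside the set. Each demands at most four, and no more than it has itself. The demands of sets of forced vertices amount to a lower bound $|A_f|\ge\ell_f$, and all numbers $\ell_f$ can be computed in linear time. Rounding up, we may assume $\ell_f\equiv p_f\pmod 2$ and $0\le\ell_f\le\min\{p_f,5\}$. The other sets in the list are single optional vertices, adjacent pairs and triangles. The conditions of~\cite{hrr12} thus read as follows.

\begin{condition}[parity and matching]\label{c:match}
The number $p_f+|A_f|$ is even, and $|A_f|\ge\ell_f$. Moreover, $p_f+|A_f|$ is at least $4$ if $A_f$ contains two adjacent vertices, and at least $6$ if it contains a triangle.
\end{condition}

A \emph{leaf component} of $f$ is a 2-edge-connected component that meets exactly one bridge on the boundary of $f$.

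\begin{condition}[$c$-connectivity, for $c=1,2$]\label{c:conn}
If $z_f>1$, every component incident to $f$ assigns at least $c$ valencies to $f$. If $c=1$, then $p_f+|A_f|\ge 2z_f-2$. If $c=2$, every leaf component of $f$ assigns a valency to $f$.
\end{condition}

\begin{theorem}[{\cite[Sections 3 and 4]{hrr12}}]\label{thm:hrr}
Let $c\in\{0,1,2\}$. An instance of $c$-connected \fera is solvable if and only if some assignment satisfies Condition~\ref{c:match} and, if $c\ge1$, Condition~\ref{c:conn} for all faces. Given such an assignment, a solution can be computed in $O(n)$ time.
\end{theorem}

\subsection{A Planar Assignment Graph}

We view an edge as a \emph{wire} with value~1 if it is in the perfect matching, and~0 otherwise. Subdividing a wire once negates it. Ending it in a vertex of degree~1 fixes it to~1, and deleting it fixes it to~0. A triangle with one wire at each vertex forces an odd sum, so a chain of triangles prescribes the parity of any number of wires.

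A 4-cycle with wires $x_1,\dots,x_4$ enforces exactly $x_1+x_3=x_2+x_4$. Negating $x_1$ and $x_2$ gives a \emph{switch}, which enforces $x_2+x_3=x_1+x_4$. A \emph{filter} for a bundle of parallel wires is a wire that starts with value~0, crosses each wire of the bundle in a switch, and ends with value~1. It can be satisfied if and only if the sum of the bundle is positive, and it lowers this sum by one. Using $r$ filters and then fixing the bundle to~0, we prescribe the sum $r$. With negations, every equation with coefficients $\pm1$ on a bounded number of wires has a planar gadget of bounded size.

\begin{lemma}\label{lem:reduction}
In time linear in its size, we can construct a planar graph that has a perfect matching if and only if an assignment as in Theorem~\ref{thm:hrr} exists. A perfect matching yields such an assignment in linear time. The size is $O(n)$ for $c=0,2$, and $O(zn)$ for $c=1$.
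\end{lemma}

\begin{proof}
Every optional vertex becomes a vertex with one wire into each of its two faces, and the wire with value~1 indicates its assignment. We cut each face into a disk, so that its wires arrive in a linear order that follows the boundary walks, and place a gadget in this disk. A face is \emph{special} if $c\ge1$ and $z_f>1$, or if $c=2$ and it has a leaf component. For all other faces Condition~\ref{c:conn} is void.

\textbf{Case I: $f$ is special.} Two adjacent vertices of $A_f$ lie in one 2-edge-connected component. Condition~\ref{c:conn} provides a third valency, and parity a fourth. A triangle of optional vertices is a component of $G$. If its other face is incident to no other component, Condition~\ref{c:match} for that face puts the whole triangle into $A_f$, and we require $p_f+|A_f|\ge6$. Otherwise Condition~\ref{c:conn} for that face keeps one of its vertices out of $A_f$. For $c=2$, a component with a bridge on $f$ has two leaf components, so it assigns two valencies automatically.

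What remains is the parity of $|A_f|$, one bound $|A_f|\ge\ell$, and bounds $|A_f\cap I_i|\ge b_i$ with $b_i\in\{1,2\}$. Here $\ell=O(1)$ for $c=2$, and $\ell=O(z_f)$ for $c=1$. Each $I_i$ consists of the optional vertices on $f$ of a component or a leaf component. These sets are disjoint, and we cut $f$ so that each is consecutive. We apply $b_i$ filters to $I_i$, then $\max\{0,\ell-\sum_ib_i\}$ filters to all wires, and finally prescribe the parity.

\textbf{Case II: $f$ is not special.} A \emph{thread} is a component of the subgraph induced by the optional vertices. It is \emph{short} if it is an edge or a triangle. All vertices of a thread have the same two faces. Within a thread that is not short, we can permute the assignment so that neither face receives exactly two adjacent vertices. This preserves all counts. We may therefore ignore adjacencies in such threads and repair them at the end.

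Each short thread on $f$ forms a \emph{group}, and every other optional vertex is a group by itself. One more group consists of $e$ items, where $e\in\{\ell_f,\ell_f+2\}$ and $e\le p_f$. We claim that Condition~\ref{c:match} holds if and only if, for some such $e$, the items and the vertices of $A_f$ can be paired with no pair inside a group.

Such a pairing exists exactly if $e+|A_f|$ is even and no group contributes more than half of it. This implies Condition~\ref{c:match}. Conversely, under that condition $e=\ell_f$ works unless a short thread contributes two out of two or three out of four. In those cases $\ell_f+2\le p_f$, and $e=\ell_f+2$ works.

Arrange the groups on a line and take a pairing of minimum total length. Each group has at most seven members. If more than seven pairs cross one point, two of them have distinct left groups and distinct right groups. Pairing their left ends and their right ends would be shorter. Hence, if group $i$ contributes $x_i$, a pairing exists if and only if the equations
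\[
x_i=q_i+q_i',\qquad y_i'=y_i-q_i,\qquad y_{i+1}=y_i'+q_i'
\]
have a solution in $\{0,\dots,7\}$ in which the first and the last $y_i$ are~0. Here $q_i$ counts the pairs closed by group $i$, and $q_i'$ those opened by it. The equations form a planar chain of triangles. We represent each auxiliary variable by seven parallel wires, and $e-\ell_f$ by two wires of equal value, which are fixed to~0 if $\ell_f=p_f$.
\end{proof}

Theorem~\ref{thm:fera} now follows from Theorems~\ref{thm:matching} and~\ref{thm:hrr}. The reduction has a converse.

\begin{lemma}\label{lem:converse}
Planar perfect matching reduces in linear time to \fera with connected input.
\end{lemma}

\begin{proof}
We may assume that the given graph is connected and subcubic, and has an edge. Replace each vertex $v$ by a cycle $C_v$ with three consecutive vertices for each incident edge. For each edge $uv$, join the outer vertices of its two triples by two non-crossing edges. The two middle vertices have degree~2, and the face between them must take both or neither.

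If $v$ has degree at least~2, subdivide an edge of $C_v$ and attach the following to the new vertex, inside $C_v$. For degree~3, attach a pendant vertex. For degree~2, attach a path with two edges that ends in the subdivision vertex of a $K_4$ with one subdivided edge. In all cases the inside of $C_v$ can be completed if and only if it takes all but one of its middle vertices. So solutions correspond to perfect matchings.
\end{proof}

\section{Plane Digraphs in Nested Disks}\label{sec:disks}

\subsection{Disk Decompositions}

A \emph{disk decomposition} of a plane graph $G$ is a tree $T$ with inner nodes of degree~3 in which every vertex of $G$ is a leaf; other leaves are empty. Each edge of $T$ carries a simple closed curve that separates the vertices on its two sides. The curve crosses each edge between the two sides once, and no other edge. At each inner node, the three curves bound three disks that tile the sphere and pairwise share one boundary segment. This is a topological form of the carvings of Seymour and Thomas~\cite{st}.

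The \emph{size} $s(Q)$ of a node $Q$ is one plus the number of edges crossed by the curves at $Q$. The \emph{weight} of the decomposition is $W=\sum_Qs(Q)^2$. The depth of $T$ may be large.

\begin{lemma}\label{lem:decomp}
Given a plane subcubic graph on $n$ vertices, we can subdivide each edge an even number of times, adding $O(n)$ vertices, and find a disk decomposition of weight $O(n\log n)$ of the result. This takes $O(n\log n)$ time.
\end{lemma}

\begin{proof}
We recurse on plane multigraphs that have $N$ ordinary vertices of degree at most~3, and $h$ pairwise non-adjacent \emph{hubs} of total degree $b$. We will have $h=O(1)$. If $N$ is below a large constant, any decomposition will do. To find one, add auxiliary edges that make the graph biconnected and split off the vertices in the order of an $st$-numbering.

Otherwise extend the instance to a simple triangulation of size $O(N)$. For any vertex weights, Miller's algorithm~\cite{miller} finds in linear time a simple cycle of length $O(\sqrt N)$ with at most $2/3$ of the weight strictly on either side. Put a small disk around each hub on the cycle. A curve running just outside the cycle divides the rest of the sphere into two disks $K_1$ and $K_2$. Their common boundary crosses edges $O(\sqrt N)$ times, and we subdivide the edge on both sides of each crossing. Instance $i$ consists of $K_i$, with the rest of the sphere contracted to a new hub.

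From the two trees returned we remove the leaves of the new hubs. We join the loose ends by a path with one node for each hub on the cycle, and attach that hub there as a leaf. The curves along the path bound $K_1$ with the small disks added one by one. This creates $O(1)$ nodes of size $O(b+\sqrt N)$.

As in~\cite{fr,kms}, we balance in turn the ordinary vertices, the edges at hubs (counted at their ordinary ends) and the hubs. Every level adds at most one hub to an instance, and every third level keeps at most $2/3$ of the old ones. So $h=O(1)$. The number $N$ falls geometrically every three levels, and $N_1+N_2\le(1+O(N^{-1/2}))N$. Hence there are $O(\log n)$ levels, each with $\sum N=O(n)$.

Finally, $b_1+b_2\le b+O(\sqrt N)$, which gives $b_1^2+b_2^2\le1.1\,b^2+O(N)$. On every third level also $b_i\le 2b/3+O(\sqrt N)$, and the factor $1.1$ improves to $3/4$. Since $1.1^2\cdot3/4<1$, every level has $\sum b^2=O(n)$.
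\end{proof}

We root a decomposition by subdividing an edge of $T$. Each node then stands for a \emph{region}: the sphere at the root, and a disk elsewhere. The edges between the two children of a region form its \emph{seam}, and $\reg(e)$ is the region whose seam contains $e$.

The tree edge $QQ'$ gets length $s(Q)+s(Q')$. We write $\dist$ for distance in $T$, and $\dep$ for distance from the root. For an edge $e=xy$ of $G$ let $w(e)=\dist(x,y)$. Every region on this tree path counts $e$ in its size, so
\begin{equation}\label{eq:weights}
\sum_ew(e)\le2W.
\end{equation}
Let $w(x)$ be the sum of $w(e)$ over the edges at $x$, and let $w(X)=\sum_{x\in X}w(x)$.

\subsection{Open and Closed Regions}\label{sec:regions}

Consider the part of a plane digraph inside a disk. The arcs crossing the boundary are its \emph{ports}. A set of ports is \emph{reversible} if it can be reversed, together with some arcs inside, without changing any in-degree inside. The next lemma is proved in Section~\ref{sec:summary}.

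\begin{lemma}\label{lem:summary}
A disk has a \emph{summary}, of size linear in the number of its ports, such that each of the following tasks takes $O(1+m\log^3m)$ time, where $m$ is the number of ports involved.
\begin{compactenum}[(i)]
\item Update the summary after the reversal of a reversible set.
\item Given the summaries of two disks that share a boundary segment, compute the summary of their union.
\item Given also a reversible set of the union, extend it by shared ports to a set that is reversible in both disks.
\item Answer a sequence of queries, each naming a new entering port, by listing the leaving ports that it reaches inside the disk and that have not been listed before.
\end{compactenum}
\end{lemma}

We store digraphs whose arcs run along edges of $G$, with $O(1)$ arcs per edge. An arc may start or end at a \emph{dummy} of degree~1, placed next to a vertex of $G$ in the same leaf. From now on \emph{cost} is measured in units of $O(\log^3n)$ time.

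Some regions are \emph{open}, among them the root and all ancestors of open regions. The others are \emph{closed} and hold a summary. The arcs in the seams of open regions are \emph{explicit}, which means that we know their directions. We need four operations.

\emph{Opening and closing.} An open region $Q$ without open children is closed by Lemma~\ref{lem:summary}(i) and~(ii), and it remembers the directions of its ports and its seam. When it is opened again, the seam gets its old directions if the ports are unchanged. Otherwise we use~(iii). Both operations cost $O(s(Q))$; leaves are handled directly. The digraph \emph{represented} is the one obtained by opening everything. Opening and closing do not change it.

\emph{Editing.} An arc can be inserted or deleted when the leaves at both ends are open.

\emph{Searching.} By~(iv) we can run a breadth-first search on the explicit arcs within an open region $Q$, passing through a maximal closed region in one step. The cost is the total size of the open regions in $Q$. A search for reachable arcs can be continued to the parent of $Q$, at the cost of the additional open regions.

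\emph{Reversing a path.} Let $x$ and $y$ lie in open leaves. We find a shortest sequence of explicit arcs from $x$ to $y$ and reverse them. If the sequence passes through a closed region several times, the paths inside are disjoint, since otherwise there would be a shortcut. So the ports reversed there form a reversible set. By Observation~\ref{obs:reverse}, the represented digraph changes by the reversal of a path from $x$ to $y$, followed by the reversal of some cycles.

\section{Maximum Matching in Planar Graphs}\label{sec:matching}

The main step either enlarges a matching considerably or shows that it is nearly maximum.

\begin{lemma}\label{lem:run}
There is a constant $C$ with the following property. Let $G$ be a plane subcubic graph with at most $n$ vertices and a rooted disk decomposition of weight $W$. Let $M$ be a matching of an induced subgraph $G'$ such that every exposed vertex of $G'$ is incident, in $G$, to the seam of the root. Given a positive $k\ge\nu(G')-|M|$, we can compute in $O(W\log^5n)$ time a matching of $G'$ that covers all vertices covered by $M$ and has $|M|+a$ edges, where
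\[
\nu(G')-|M|\le k/4+Ca .
\]
\end{lemma}

Sections~\ref{sec:search}--\ref{sec:progress} prove this lemma. Let $\hat w(x)$ be the sum of $w(y)$ over the vertices $y$ that are at most two edges away from $x$ in $G$. By~\eqref{eq:weights}, $\sum_x\hat w(x)=O(W)$. For a large constant $C_0$ put
\[
R=C_0\,W\log n\,/\,k .
\]
We set aside all vertices with $\hat w(x)>R/4$, together with their partners in $M$. These are $O(k/C_0)$ vertices. The algorithm works in the remaining graph $G''$.

\subsection{The Search Graph}\label{sec:search}

Every vertex is \emph{unlabeled}, or \emph{odd}, or belongs to exactly one \emph{blossom}. Blossoms and odd vertices are called \emph{cells}. We maintain a digraph $D$ on the labeled vertices and some dummies, called \emph{sources}. Initially every exposed vertex $x$ is a blossom, and all other vertices are unlabeled. We place a source at the far end of an edge at $x$ in the seam of the root, with a \emph{source arc} to $x$. Note that $x$ and its source have depth at most $R/4$.

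\begin{condition}[search graph]\label{c:search}
\leavevmode
\begin{compactenum}[(1)]
\item Every arc between two cells joins a blossom and an odd vertex, and source arcs end in blossoms.
\item Every odd vertex has exactly one leaving arc. Every blossom has exactly one entering arc and induces a factor-critical subgraph.
\item Every labeled vertex is reachable from a source.
\item We hold a perfect matching of the unlabeled vertices.
\end{compactenum}
\end{condition}

Take the matching in (4) and the arcs leaving odd vertices. In each blossom add a matching that misses only the head of the entering arc. The result is a matching that exposes exactly the heads of the source arcs. Note that (3) says $\rho_D(X)\ge1$ for every non-empty set $X$ of labeled vertices.

\begin{algrule}[scanning an edge $uv$ from a vertex $u$ of a blossom $B_u$]\label{r:scan}
\leavevmode
\begin{compactenum}
\item If $v\in B_u$, do nothing. If $v$ is odd, add the arc $uv$.
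\item If $v$ is unlabeled with partner $v'$, make $v$ odd, make $\{v'\}$ a blossom, and add the arcs $uv$ and~$vv'$.
\item Suppose $v$ lies in another blossom $B_v$, and there are arc-disjoint paths from sources to $u$ and to $v$. Then \emph{augment}: reverse the paths, delete their sources, and \emph{release} the set $Z$ of vertices that are no longer reachable from a source. Released vertices lose their labels and arcs.
\item If there are no such paths, \emph{shrink}: take the minimal union of cells $X\supseteq B_u\cup B_v$ with $\rho_D(X)=1$, and make it one blossom.
\end{compactenum}
\end{algrule}

Arc-disjoint paths from sources in the digraph with contracted cells lift to $D$, because each blossom has one entering arc, which reaches all its vertices. So $X$ exists by Menger's theorem, and it is unique by submodularity. In a shrinking, $B^*$ denotes an old blossom in $X$ with the most vertices, and $Y=X\setminus B^*$.

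\begin{lemma}\label{lem:scan}
Rule~\ref{r:scan} preserves Condition~\ref{c:search}. In an augmentation, every vertex of $Z$ is reachable from $u$ or $v$ within $Z$, and every arc leaving $Z$ ends in an odd vertex. In a shrinking, $G[Y]$ is connected.
\end{lemma}

\begin{proof}
The first two cases are clear. The reversals in an augmentation lower $\rho_D$ of a labeled set by the number of $u,v$ it contains. So no arc enters $B_u$ or $B_v$, while every other blossom has one entering arc, which still reaches all its vertices. Hence $Z$ is a union of cells that contains $B_u$ and $B_v$. An odd vertex lies in $Z$ if and only if the head of its leaving arc does. Thus arcs leaving $Z$ end in odd vertices, and $uv$ and the arcs leaving the odd vertices of $Z$ extend to a perfect matching of $Z$. The part of $Z$ not reachable from $u$ or $v$ has no entering arc and had none before, so it is empty.

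Now consider a shrinking. If the arc entering $X$ ended in an odd vertex, or if the arc leaving an odd vertex of $X$ left $X$, we could remove that vertex from $X$. So (1) and the arc counts in (2) are preserved.

For the rest of the proof, contract the cells and reverse a path from a source to $B_u$. Then no arc enters $X$ or $B_u$. Every cell of $X$ is reachable from $B_u$, since every non-empty set avoiding $B_u$ still has an entering arc. Every cell of $X$ other than $B_u$ reaches $B_v$, by minimality. The arcs leaving odd vertices match all cells of $X$ except $B_u$, and directed paths alternate with respect to this matching. Exchanging along a path from $B_u$ exposes any given blossom. Exchanging along a path from an odd vertex to $B_v$, followed by $vu$, exposes that odd vertex. As the cells are factor-critical, so is $G[X]$.

If $B^*=B_u$, all other cells reach $B_v$ while avoiding $B^*$. Otherwise let $t$ be the tail of the arc entering $B^*$. Then $B_u$ reaches $t$ while avoiding $B^*$. A path from any other cell of $Y$ to $B_v$ either meets $t$ before $B^*$, or avoids $B^*$ and can be continued by $vu$. So $G[Y]$ is connected.
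\end{proof}

With each blossom we keep the contracted digraph from this proof. The matching inside a blossom can then be recovered recursively, by one graph search per nested blossom, at cost linear in its number of vertices.

\begin{lemma}\label{lem:cost}
Suppose that exactly $u$ and its ancestors are open, and $\dep(u)=O(R)$. Then an augmentation can be recognized and performed at cost $O(R+w(Z))$, and a shrinking at cost $O(w(Y))$.
\end{lemma}

\begin{proof}
\textbf{The global test.} Open $v$. All source arcs are explicit. Find a source that reaches $u$, open it, and reverse a path from it to $u$. The two paths exist if and only if $v$ is now reachable from another source. If it is not, reverse a path from $u$ back to the first source. This costs $O(R)$.

To find $Z$ after an augmentation, mark the explicit arcs reachable from the sources. As long as a maximal closed region has an unmarked port, open it and continue marking inside it. By Lemma~\ref{lem:scan} this opens all leaves in $Z$. Every region opened lies on the tree path of an arc with its tail in $Z$. So the cost is $O(R+w(Z))$.

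\textbf{Inspecting cells.} We look for $X$ within an \emph{area}, a connected set of open regions that starts as the leaf $u$. Its cost is its total size. To \emph{inspect} a cell that has a vertex in the area, we extend the area to the ends of its entering arcs.

For a blossom $B$ we must know in which direction to extend. Each closed region $Q$ stores $\rho_D(B\cap Q)$ for every blossom $B$ with an inner arc among the ports of $Q$. This number is not changed by reversals while $Q$ is closed. On closing $Q$, we obtain it by adding the children's numbers and subtracting the inner arcs of $B$ in the seam. The arc entering $B$ ends in $Q$ if and only if the number exceeds the number of inner arcs of $B$ entering $Q$. Whenever a region joins the area, we make this test for its closed children and record the positive answers; a leaf is checked directly. Without a positive answer for $B$, we extend the area upwards.

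Let $B_0$ be the blossom in which the arc entering $X$ ends. Every arc between cells of $X$ has an end in $Y$, the graph $G[Y]$ is connected, and $Y$ contains $u$ or $v$. Hence all inspections of cells of $X$ other than $B_0$ together add at most $w(Y)$ to the cost, whatever else is inspected.

\textbf{An attempt with budget $b$.} Run a depth-first search on the cells, backwards from $B_u$. If it finds a source, let $P$ be its stack. Otherwise interrupt it when its cost reaches $2b$, and let $P$ be the shortest stack that occurred since the cost was $b$. The stack includes the cell under inspection. Now search backwards from $B_u$ and $B_v$, treating the arcs of $P$ as reversed and not inspecting the last cell of $P$. The attempt fails if this second search costs more than $b$, or meets a source, or meets the last cell of $P$ and that cell is odd.

Suppose the attempt succeeds and visits the set $X'$. Then $X'$ meets $P$ in an initial part, and the only arc of $D$ entering $X'$ ends in the last cell of that part. So $\rho_D(X')=1$ and $X\subseteq X'$. The initial part extends to a path between a source and $B_u$, which enters $X$ exactly once. Thus the second search never leaves $X$, and $X'=X$.

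Suppose $X$ exists and $b>w(Y)$. The first search reaches $B_0$ before its cost is $b$. It never retreats from $B_0$, because a source can be found from there without re-entering $X$. If it does re-enter $X$ at some cell, then it inspects only cells of $X$ other than $B_0$ while that cell is on the stack. This costs less than $b$, so that cell is not in $P$. Hence $P$ contains $B_0$ and no cell of $X$ after it. The second search therefore stays in $X$ and need not inspect $B_0$, and the attempt succeeds.

We make attempts with $b=1,2,4,\dots$ and run the global test once, when $b$ first exceeds $R$. After a shrinking, $X$ keeps the name of $B^*$. We update the stored numbers by opening and closing the leaves of $Y$ and their neighbors in $G$. This gives the claimed costs.
\end{proof}

\subsection{Tokens and Tasks}

The order of the scans is determined by a second digraph $H$ on the labeled vertices. Between cells it has the same arcs as $D$, possibly with other directions. It has no source arcs. Instead, one \emph{token} starts at each exposed vertex. An arc of $H$ is either \emph{fresh} or \emph{used}, and paths and reachability in $H$ always refer to used arcs only.

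A \emph{task} is a pair $(y,e)$ of a vertex and an incident edge, and its region is $\reg(e)$. Every fresh arc is a task at its tail. The other tasks are \emph{scan tasks}. Initially every edge at an exposed vertex has a scan task there. We store the used arcs as in Section~\ref{sec:regions}, and each task as an arc from $y$ to a dummy at the other end of $e$.

The \emph{excess} of a union of cells $X$ is
\[
g(X)=\rho_H(X)+(\text{number of tokens in }X)-\rho_D(X),
\]
where $\rho_H$ counts both fresh and used arcs. It is the sum of the excesses of the cells of $X$.

\begin{algrule}[a step of a token at $x$]\label{r:step}
\leavevmode
\begin{compactenum}
\item Among the tasks reachable from $x$, choose one, $(y,e)$, whose region $Q$ is lowest. We call $Q$ the region of the step. If no task is reachable, the token is \emph{stuck} and makes no further steps.
\item Reverse a path from $x$ to $y$ in $H$, move the token to $y$, and remove the task.
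\item If the task was a fresh arc $yy'$, the arc becomes used. If $y'$ reaches a task whose region lies strictly below $Q$, also reverse the arc and move the token to $y'$.
\item If it was a scan task, apply Rule~\ref{r:scan} to $e$ with $u=y$, and update $H$ as follows.
\begin{compactenum}[(a)]
\item New arcs of $D$ are added to $H$ as fresh arcs. A new blossom $\{v'\}$ gets scan tasks for its edges other than $vv'$.
\item Released vertices are deleted from $H$, together with their arcs, tasks and tokens.
\item If $X$ is shrunk and $g(X)=0$, \emph{rebuild} it. Delete all arcs of $H$ inside $X$ that have an end in $Y$. If $u\in B^*$, add $uv$ and a spanning tree of $G[Y]$ directed away from $v$. Otherwise add a spanning tree of $G[Y]$ directed away from $u$, and restore the arc that entered $B^*$. All these arcs are fresh. The formerly odd vertices get scan tasks for their edges that are not arcs of $D$.
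\end{compactenum}
\end{compactenum}
\end{algrule}

A shrinking with $g(X)>0$ leaves $H$ as it is. In a rebuild, $\rho_D(X)=1$ and $X$ holds the acting token. So no arc of $H$ enters $X$, and $X$ holds no other token. From now on $a$ is the total number of augmentations.

\begin{lemma}\label{lem:excess}
The excesses of the cells are non-negative and sum to at most $2a$. Let $B$ be a blossom with $g(B)=0$. Then the arcs of $H$ inside $B$ form a spanning tree, directed away from the token in $B$ or from the head of the arc entering $B$. Every edge with exactly one end in $B$ is an arc or has a scan task at that end.
\end{lemma}

\begin{proof}
Moving tokens and adding arcs to both digraphs do not change excesses. An augmentation raises $g(B_u)$ and $g(B_v)$ by one. After it $\rho_D(Z)=0$, so $g(Z)\ge\rho_H(Z)$. Deleting $Z$ raises the excess of an odd vertex outside by one for each arc that enters $Z$ in $H$, and changes no other excess. This proves the first claim.

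By Lemma~\ref{lem:scan}, a blossom that is not released loses no arc to other cells in a release. So $B$ has had excess~0 since it was formed. It is a single vertex or was rebuilt, and in the latter case $B^*$ had excess~0 as well. By induction the remaining claims hold when $B$ is formed. At that moment, in-degree plus number of tokens equals~1 at each vertex of $B$, and reversals preserve this. A scan at $B$ turns the edge into an arc or an inner edge, or releases $B$.
\end{proof}

The \emph{home} of a vertex is the lowest region of a task that it reaches. If it reaches none, its home is $\infty$, which we regard as a region above the root. The next lemma shows that ``lowest'' is well defined, and that tokens find their tasks by walking up the tree.

\begin{lemma}\label{lem:home}
If $x$ reaches a task $(y,e)$, then $x$ lies in $\reg(e)$. The home of a vertex never moves down, except for vertices of $Y$ in a rebuild.
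\end{lemma}

\begin{proof}
We use induction. It suffices to show that a vertex gains only tasks whose regions contain its previous home. Deletions and reversals of cycles are harmless.

Consider a step with region $Q$. The reversal of the path affects only vertices that reach the path. These reach the chosen task, so their homes lie in $Q$. They gain only tasks that were reachable from the token, and the regions of those contain $Q$.

Suppose a fresh arc $yy'$ becomes used. If it keeps its direction, the vertices reaching $y$ gain the tasks reachable from $y'$. If it is reversed, the vertices reaching $y'$ gain the tasks reachable from $y$. In both cases, by the test in Rule~\ref{r:step}, the vertices had their homes in $Q$ and the regions of the tasks contain $Q$.

A fresh arc $uv$ created by scanning $uv$ replaces the scan task $(u,uv)$. Every other new task belongs to a newly labeled vertex or to a vertex of $Y$ in a rebuild. No used arc enters such a vertex, so only the vertex itself reaches the task.
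\end{proof}

In particular, a stuck token never reaches a task again. Many stuck tokens certify that the matching is almost maximum.

\begin{lemma}\label{lem:barrier}
If $H$ contains $t$ stuck tokens, every matching of $G''$ exposes at least $t-4a$ vertices.
\end{lemma}

\begin{proof}
Let $S$ be the set of vertices reached by these tokens. It holds no task, so no arc of $H$ leaves it. Let $A$ be the set of its odd vertices, and $\mathcal B$ the set of blossoms that meet it. In $H$, an odd vertex $x$ with $j$ tokens has $1+j-g(x)$ leaving arcs. The entering arcs and tokens of a blossom $B$ number $1+g(B)$. Counting the arcs from $A$ to $\mathcal B$ gives $|\mathcal B|\ge|A|+t-2a$.

All but at most $2a$ members of $\mathcal B$ have excess~0. By Lemma~\ref{lem:excess}, such a blossom lies in $S$, as does the tail of its entering arc, if there is one. It holds no scan task, so all edges leaving it are arcs, and their other ends lie in $A$. Thus $G''-A$ has at least $|A|+t-4a$ components of odd order.
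\end{proof}

\subsection{Scheduling and Progress}\label{sec:progress}

The \emph{price} of a scan task at $y$ is $\hat w(y)$, and the price of a fresh arc $e$ is $w(e)$. Each token has its own \emph{time} $\theta$, initially~0. Consider a step from $x$ with region $Q$ and price $\pi$ that starts at time $\theta^-$. We put
\[
\theta^+=\theta^-+2\dist(x,Q)
\]
and advance the time of the token to $\theta^++\pi$. During $[\theta^+,\theta^++\pi)$ the token is said to \emph{pay} at the vertex where the step ends. A token \emph{retires} when its time exceeds $R$. It is \emph{active} if it is not retired, stuck or deleted. The \emph{clock} of a token $\sigma$ is $\kappa(\sigma)=\theta(\sigma)+\dep(\sigma)$. A step raises the clock by its price plus the length of its walk up and down the tree.

\begin{algrule}[scheduling]\label{r:schedule}
Let $x$ be the position of the token considered last, initially any leaf. Apply Rule~\ref{r:step} to an active token $\sigma$ that minimizes $\kappa(\sigma)+\dist(x,\sigma)$. Stop when no token is active.
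\end{algrule}

For the analysis, a vertex counts as a new vertex each time it is labeled, and likewise an arc each time it is created. Let $Z^*$ be the set of all vertices that are ever released. The following lemma is the key to the running time.

\begin{lemma}\label{lem:waste}
For every $t$, at most $2a$ tokens pay at time $t$ at a vertex of $Z^*$. At most $2a$ tokens are deleted.
\end{lemma}

\begin{proof}
A \emph{border arc} is an arc with exactly one end in $Z^*$; this includes source arcs. In $D$, every border arc leaves $Z^*$ at the moment it is deleted. The reversals in $D$ add up to cycles and $2a$ paths from sources into $Z^*$. Hence exactly $2a$ border arcs entered $Z^*$ when they were created.

Blossoms are released as a whole, so a border arc of $H$ never lies inside a blossom. It has the same initial direction in $H$ as in $D$, and one of its ends is odd throughout its life.

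We give every reversal in $H$ a region. For the path of a step, including the fresh arc if that is reversed, it is the region of the step. For a cycle it is the common home of its vertices. All vertices on the path in item~2 of Rule~\ref{r:step} have home $Q$. So the region of any reversal of a used border arc is the current home of its odd end, and it contains both ends. If the arc was reversed while fresh, the region of that reversal was the lowest one containing both ends. By Lemma~\ref{lem:home}, the regions of successive reversals of a border arc form an increasing chain.

Next consider a step~1 from $x_1$ and a later step~2 from $x_2$ whose region $Q_2$ contains that of step~1. When a token $\sigma$ is chosen, Rule~\ref{r:schedule} and the triangle inequality give $\kappa(\sigma)\le\kappa(\sigma')+\dist(\sigma,\sigma')$ for all active $\sigma'$. Clocks grow at least by the distance moved. Hence
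\[
\theta_1^-+\dep(x_1)\le\theta_2^-+\dep(x_2)+\dist(x_1,Q_2)+\dist(x_2,Q_2),
\]
which simplifies to
\begin{equation}\label{eq:causal}
\theta_1^-\le\theta_2^+ .
\end{equation}

Call a step \emph{early} if it has $\theta^+\le t$. Also call a step or a cycle reversal early if its region is contained in the region of a later step with $\theta^+\le t$. By the chain property, the early reversals of a border arc form an initial part of all its reversals. By~\eqref{eq:causal}, every early step has $\theta^-\le t$. So the early steps of a token form an initial part of its steps. If the token pays at time $t$, this part ends with the step being paid.

Add up the early reversals as a flow. Its net value into $Z^*$ on a border arc is at most~1 if the arc was created entering $Z^*$, and at most~0 otherwise. Cycles contribute nothing to the total. The tokens that start in $Z^*$ correspond to the source arcs among the border arcs. So at most $2a$ tokens are in $Z^*$ after their early steps. This proves the first claim, and a sufficiently large $t$ gives the second.
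\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:run}]
\textbf{Progress.} In each step a token descends in $T$ by at most the price. Initial depths and prices are at most $R/4$. A token that has paid $\pi$ in total therefore has depth at most $R/4+\pi$ and time at most $R/2+3\pi$. Hence a retired token has paid at least $R/6$. A step starts at time at most $R$ and at depth at most $5R/4$, so no time exceeds $4R$.

Let $\Pi$ be the total price paid. Each vertex of $G''$ has at most one copy outside $Z^*$, and each copy gets at most three scan tasks. So scans outside $Z^*$ have total price $O(W)$. Each copy belongs to $O(\log n)$ sets $Y$, because each time it stops being odd or its blossom at least doubles. So the fresh arcs of rebuilds outside $Z^*$ have total price $O(W\log n)$.

All other scans and fresh arcs of rebuilds are paid in $Z^*$. By Lemma~\ref{lem:waste} their total price is at most $2a\cdot4R$. The fresh arcs added in item~4(a) of Rule~\ref{r:step} have total price at most that of the scan that creates them. Altogether,
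\begin{equation}\label{eq:price}
\Pi\le O(W\log n)+16\,aR ,
\end{equation}
with a constant independent of $C_0$.

At most $6\Pi/R\le O(k/C_0)+96a$ tokens retire, and at most $2a$ are deleted. All others are stuck. By Lemma~\ref{lem:barrier}, the initial matching of $G''$ is within $O(k/C_0)+51a$ edges of the maximum. The vertices set aside add $O(k/C_0)$. For $C=51$ and large $C_0$ this gives the claimed inequality.

\textbf{Running time.} Since $a\le k$, inequality~\eqref{eq:price} gives $\Pi=O(W\log n)$. The initial depths sum to $O(W)$ by~\eqref{eq:weights}, so the final clocks sum to $K=O(W\log n)$. Building $D$ and $H$, and reading off the matching at the end, cost $O(W)$.

Before a step, exactly the leaf of the token and its ancestors are open. We search in $H$ within larger and larger ancestors $Q$, until we reach a task in the seam of $Q$. This is correct by Lemma~\ref{lem:home}, since every path to a task stays in its region. The reversal, the test at $y'$ and the first two cases of Rule~\ref{r:scan} then cost $O(\dist(x,Q)+\pi)$. A stuck token costs its depth once. The total is $O(K)$.

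Augmentations and shrinkings cost what Lemma~\ref{lem:cost} states, and the updates of $H$ touch the same leaves. A scan has price at least $w(v)+w(v')$ if it labels $v$ and $v'$. So $w$ sums to $O(W+\Pi)$ over all copies of vertices. Each copy lies in at most one set $Z$ and in $O(\log n)$ sets $Y$. The total is $O(aR+W\log^2n)=O(W\log^2n)$.

For Rule~\ref{r:schedule}, each closed region $Q$ stores the minimum of $\kappa(\sigma)+\dist(Q,\sigma)$ over the active tokens inside it. Each region on the open path stores the minimum over those outside it. A value follows from neighboring values in constant time. After a step we refresh the open path below the region of the step, and after an augmentation the whole path.

It remains to bound the cost $\dist(\sigma,\sigma')$ of passing from a token $\sigma$ to the next token $\sigma'$. If $\sigma$ is still active, Rule~\ref{r:schedule} gives $\dist(\sigma,\sigma')\le\kappa(\sigma)-\kappa(\sigma')$. Otherwise let $j$ tokens be active. One of them has clock, and hence depth, at most $K/j$. Comparing $\sigma'$ with it gives $\dist(\sigma,\sigma')\le\kappa(\sigma)-\kappa(\sigma')+2K/j$. Each $j$ occurs at most once in this way. The differences of clocks telescope to at most $K$, so the total is $O(K\log n)$.

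The overall cost is $O(W\log^2n)$, which is $O(W\log^5n)$ time.
\end{proof}

\subsection{Divide and Conquer}

\begin{proof}[Proof of Theorem~\ref{thm:matching}]
In the situation of Lemma~\ref{lem:run} we can find a maximum matching of $G'$ in $O(W\log^6n)$ time. Start with $k=n$ and apply the lemma repeatedly. If $a<k/(4C)$, the matching is within $k/2$ of the maximum, and we halve $k$. The other case occurs at most $4C$ times for each $k$. We stop when $k<1$.

Now make the input subcubic and compute the tree $T$ of Lemma~\ref{lem:decomp}. Given a subtree $T'$ and an induced subgraph $G'$ whose vertices lie in $T'$, we find a maximum matching of $G'$ recursively. A single node is trivial. Otherwise some edge splits $T'$ into two parts, each with at most $3/4$ of the nodes. We root $T'$ at this edge and replace the branches of $T$ outside $T'$ by empty leaves. This gives a disk decomposition of $G'$ of weight $O(\sum_{Q\in T'}s(Q)^2)$. Let $S$ be the set of ends of the edges in the seam of the root. Two recursive calls yield a maximum matching $M$ of $G'-S$.

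One alternating search~\cite{gt} finds the Gallai--Edmonds decomposition~\cite{lp} of $G'-S$ in linear time. It provides a set $A$ such that the odd components of $G'-S-A$ are factor-critical. The matching $M$ matches $A$ into distinct odd components, misses one vertex within each odd component, and is perfect on the other components.

The bipartite graph between the contracted odd components and $A\cup S$ is planar. We compute a maximum matching of it by~\cite{bkmnw}, which takes $O(N\log^3N)$ time on $N$ vertices. Using only its augmenting paths relative to $M$, we keep $A$ covered. One more alternating search in each odd component extends the result to a matching of $G'$.

Let $\mathcal K$ be the set of odd components reachable from unmatched ones by alternating paths in the bipartite graph, and let $A'$ be the set of their neighbors. Then $A'$ is matched into $\mathcal K$. No matching of $G'$ has more than $|A'|+\sum_{J\in\mathcal K}(|J|-1)/2$ edges that meet $A'$ or a member of $\mathcal K$. Our matching has this many edges inside that part, so we can fix them and delete the part. All remaining exposed vertices lie in $S$, and the first paragraph applies.

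The recursion has depth $O(\log n)$, and the weights on each level sum to $O(n\log n)$. The total time is $O(n\log^8n)$.
\end{proof}

\section{Proof of the Summary Lemma}\label{sec:summary}

We now prove Lemma~\ref{lem:summary}.

\paragraph{Distances.}
Number the ports $1,\dots,m$ around the disk. Let \emph{gap} $i$ be the part of the boundary between ports $i$ and $i+1$. Gaps $0$ and $m$ coincide and form the \emph{base}. Consider curves in the disk that avoid the vertices. The length of a curve is the number of times an arc crosses it from left to right. We orient the disk so that, for $a<c$, a simple curve from gap $a$ to gap $c$ has the ports in $(a,c]$ on its left. Let $d(a,c)$ be the least length of a curve from gap $a$ to gap $c$. Then $d(i-1,i)+d(i,i-1)\le1$. If $a,a',c,c'$ occur in this order around the boundary, in either direction, curves from $a$ to $c$ and from $a'$ to $c'$ meet. Hence
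\begin{equation}\label{eq:monge}
d(a,c)+d(a',c')\ge d(a,c')+d(a',c).
\end{equation}

Call an integer function $h$ on the gaps \emph{feasible} if $h(c)-h(a)\le d(a,c)$ for all $a,c$. A set of ports is reversible if and only if some feasible $h$ changes its value exactly at these ports. This is the usual planar duality~\cite{mn}. Indeed, the reversed arcs are balanced at every vertex, so they are the level lines of a function on the faces. Conversely, a feasible $h$ extends to all faces by shortest distances. The reversal turns $d(a,c)$ into $d(a,c)+h(a)-h(c)$.

\paragraph{The summary.}
Put $\alpha(a)=d(a,0)$ and $\beta(c)=d(0,c)$. For $0\le a\le c\le m$ define
\[
U(a,c)=\alpha(a)+\beta(c)-d(a,c),\qquad L(a,c)=\alpha(c)+\beta(a)-d(c,a).
\]
Both functions vanish if $a=0$ or $c=m$. By~\eqref{eq:monge}, both satisfy
\begin{equation}\label{eq:super}
F(l,r)-F(l-1,r)-F(l,r+1)+F(l-1,r+1)\ge0 .
\end{equation}
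We call an integer function with these properties a \emph{counting function}. If we take the left-hand side of~\eqref{eq:super} as the multiplicity of the interval $[l,r]$, then $F(a,c)$ counts the intervals containing $[a,c]$. The number of intervals of $U$ with left end $l$ is $U(l,l)-U(l-1,l)\le d(l,l-1)+d(l-1,l)\le1$. The same holds for right ends and for $L$. The summary consists of $\alpha$, $\beta$ and the two lists of intervals. A reversal changes only $\alpha$ and $\beta$, which proves~(i).

A counting function with $N$ intervals can be evaluated in $O(\log m)$ time by orthogonal range counting, after $O(N\log m)$ preprocessing. Conversely, suppose we can evaluate it in this time and know $O(N)$ candidates for the left ends. Then binary search on the monotone functions $r\mapsto F(l,r)-F(l-1,r)$ \emph{recovers} its intervals in $O(N\log^2m)$ time. In particular, we can move the base to any gap.

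\paragraph{Gluing.}
For (ii), let the disks share $r$ ports. Move both bases to one end of the shared segment and join the disks there. This gives one disk with $m$ ports, whose summary is the concatenation of the two summaries. For $t=1,\dots,r$ we now identify port $t$ with port $m+1-t$. This merges gaps $t$ and $t'=m-t$ into a new base. An index $t$ marks the quantities after $t$ identifications; they are defined on the gaps $t,\dots,t'$. We have
\begin{gather*}
\alpha_t(a)=\min\{d_{t-1}(a,t),d_{t-1}(a,t')\},\qquad \beta_t(c)=\min\{d_{t-1}(t,c),d_{t-1}(t',c)\},\\
d_t(a,c)=\min\{d_{t-1}(a,c),\ \alpha_t(a)+\beta_t(c)\}.
\end{gather*}
With $\varphi_t=\alpha_t-\alpha_{t-1}$ and $\psi_t=\beta_t-\beta_{t-1}$ this becomes
\begin{align}
\varphi_t(a)&=\min\{\beta_{t-1}(t)-L_{t-1}(t,a),\ \beta_{t-1}(t')-U_{t-1}(a,t')\},\notag\\
\psi_t(c)&=\min\{\alpha_{t-1}(t)-U_{t-1}(t,c),\ \alpha_{t-1}(t')-L_{t-1}(c,t')\},\notag\\
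U_t(a,c)&=\max\{0,\ U_{t-1}(a,c)+\varphi_t(a)+\psi_t(c)\}.\label{eq:rec}
\end{align}
The function $L$ obeys~\eqref{eq:rec} with $\varphi_t$ and $\psi_t$ interchanged, and we treat it alongside $U$ in the same way. The functions $\varphi_t$ and $\psi_t$ involve only the intervals with left end $t$ or right end $t'$. So they have $O(1)$ breakpoints and take values in $\{-1,0,1\}$. We keep $\alpha_t$ and $\beta_t$ in segment trees. One step may change many intervals of $U$, so we process the steps in blocks.

Let $i<j$, and let $F_i$ be a counting function that agrees with $U_i$ on the \emph{rim}, where $a\le j$ or $c\ge m-j$. Define $F_{i+1},\dots,F_j$ from $F_i$ by~\eqref{eq:rec}. The recurrence is pointwise, so $F_t$ agrees with $U_t$ on the rim, and the rim values determine $\varphi_t$ and $\psi_t$ for $i<t\le j$. We claim that $F_t$ is a counting function with at most two more intervals than $F_{t-1}$.

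Indeed, $V(a,c)=F_{t-1}(a,c)+\varphi_t(a)+\psi_t(c)$ satisfies~\eqref{eq:super}. By agreement on the rim,
\[
V(t,c)=\min\{0,\,d_{t-1}(t',c)-d_{t-1}(t,c)\},\qquad V(a,t')=\min\{0,\,d_{t-1}(a,t)-d_{t-1}(a,t')\}.
\]
By~\eqref{eq:monge}, the first is non-increasing in $c$ and the second is non-decreasing in $a$. By~\eqref{eq:super}, $V$ is monotone in this way everywhere. Applying a convex non-decreasing function to such a $V$ preserves~\eqref{eq:super}. Moreover, $F_t=\max\{0,V\}$ vanishes for $a=t$ and for $c=t'$. So it is a counting function. The number of its intervals is
\[
\sum_{t<a\le t'}\bigl(F_t(a,a)-F_t(a-1,a)\bigr)\le\sum_{t<a\le t'}\bigl(V(a,a)-V(a-1,a)\bigr).
\]
The right-hand side exceeds the number for $F_{t-1}$ by at most $\varphi_t(t')-\varphi_t(t)\le2$. This proves the claim.

We compute $F_j$ from $F_i$ recursively. Let $F_i'$ keep only the intervals of $F_i$ with left end at most $j$ or right end at least $m-j$. It agrees with $U_i$ on the rim, and hence has at most $2(j-i)$ intervals. If $j=i+1$, we compute $\varphi_j$, $\psi_j$ and $F_j'$ directly. Otherwise we obtain $F_j'$ and all $\varphi_t,\psi_t$ by two consecutive recursive calls, one for each half of the block.

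Let $\Phi$ and $\Psi$ be the sums of the $\varphi_t$ and of the $\psi_t$ over the block. Unrolling~\eqref{eq:rec} gives $F_j=\max\{F_i+\Phi+\Psi,\,E\}$ with a function $E$ that does not depend on $F_i$. Since $F_i'\le F_i$,
\[
F_j(a,c)=\max\{F_i(a,c)+\Phi(a)+\Psi(c),\ F_j'(a,c)\}.
\]
We recover the intervals of $F_j$ from this formula. Their left ends are left ends in $F_i$ or $F_j'$, or breakpoints of $\Phi$. The first call has $F_0=U_0$, and every other call has input size $O(j-i)$. Each level of the recursion thus takes $O(m\log^2m)$ time, which proves~(ii).

\paragraph{Extending a reversible set.}
For (iii), glue as above and let $h$ be a feasible function for $d_r$ that describes the given set. For $t=r,\dots,1$ put
\[
h(t-1)=h(t'+1)=\min_{t\le a\le t'}\bigl(h(a)+\alpha_{t-1}(a)\bigr).
\]
As $d_t\le d_{t-1}$, the triangle inequality shows that the extended function is feasible for $d_{t-1}$. In the end it is feasible in both disks and has equal values on the two sides of the shared segment. A segment tree holding $h+\alpha_t$ needs $O(1)$ range updates per step.

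\paragraph{Reachability.}
For (iv), an entering port $q$ reaches a leaving port $p$ if and only if $\{q,p\}$ is reversible. Let $J(q)$ be the intersection of all intervals $(a,c]$ with $d(a,c)=0$ that contain $q$. Let $J'(p)$ be the intersection of all intervals $(a,c]$ with $d(c,a)=0$ that contain $p$. By the feasibility criterion, $q$ reaches $p$ if and only if $p\in J(q)$ and $q\in J'(p)$.

Sweep over $a$ and keep $\beta(\cdot)-U(a,\cdot)$ in a segment tree, with at most one range update per step. Since $d\ge0$, a minimum query gives the largest $c>a$ with $d(a,c)=0$. These values determine the left ends of all $J(q)$. The right ends and the intervals $J'(p)$ are found symmetrically. Finally, store each leaving port $p$ with the two ends of $J'(p)$ in a three-dimensional range tree, and delete it when it is listed. All queries together take $O(m\log^3m)$ time. \qed

\section{Conclusion}

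We have shown that \fera, biconnected \fera and maximum matching in planar graphs can be solved deterministically in $O(n\log^8n)$ time. We did not try to optimize the exponent of the logarithm. We leave two questions open. The first is whether linear time is possible. By Lemmas~\ref{lem:reduction} and~\ref{lem:converse}, this is the same question for \fera as for planar perfect matching. The second is whether the factor $z$ for connected \fera can be removed. It comes from the lower bound $2z_f-2$, whose planar gadget is a grid, and for large $z$ our bound does not improve on the earlier ones.

\end{document}
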